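\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\N}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\WW}{\mathcal W}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\hX}{\widehat X}
\newcommand{\IP}[1]{\left<#1\right>}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title[The Chang--Gursky--Zhang conjecture]{A sharp bound for the self-dual Weyl energy of positive conformal classes and the Chang--Gursky--Zhang conjecture}
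\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a conformal class with positive Yamabe constant on a closed oriented four-manifold satisfies $\int |W^+|^2 \geq \frac{4\pi^2}{3}(2\chi+3\tau)$, unless the manifold is diffeomorphic to $S^4$ or to a connected sum of at most three copies of $\CPb$. We also prove the conjecture of Chang--Gursky--Zhang: if the Yamabe constant is positive and $\int |W|^2 < 8 \int \sigma_2(A)$, then the manifold is diffeomorphic to $S^4$ or $\CP$. Both constants are optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $(M^4,g)$ be a closed, connected, oriented Riemannian four-manifold, with Schouten tensor $A = \frac12(\Ric - \frac16 Rg)$. The Yamabe constant and the total $\sigma_2$-curvature,
\begin{align*}
Y(g) = \inf_{u \neq 0} \frac{\int (6|\N u|^2 + Ru^2)\, dV}{\|u\|_{L^4}^2}, \qquad \sigma(g) = \int \sigma_2(A)\, dV,
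\end{align*}
depend only on the conformal class of $g$. When both are positive, Chang--Gursky--Yang \cite{CGY1,CGY2} found a conformal metric with positive Ricci curvature and constant $\sigma_2$-curvature. Gursky--Streets \cite{GS} proved that this metric is unique up to scale, except in the class of the round sphere. Such classes therefore come with a canonical metric, and one would like to know which smooth manifolds carry them. In this paper we answer that question when $\sigma$ dominates one half of the Weyl tensor.

To make this precise, regard $W^{\pm}$ as endomorphisms of $\Lambda^{\pm}$ with the Hilbert--Schmidt norm, and put $|W|^2 = |W^+|^2 + |W^-|^2$. This is one quarter of the squared tensor norm. The Euler characteristic and the signature are given by
\begin{align} \label{CGB}
8\pi^2 \chi = \int |W|^2\, dV + 4\sigma, \qquad 12\pi^2 \tau = \int \big( |W^+|^2 - |W^-|^2 \big)\, dV.
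\end{align}
For a class with $Y > 0$ and $\sigma > 0$ set
\begin{align*}
\beta(g) = \frac{1}{\sigma(g)} \int |W|^2\, dV.
\end{align*}
The standard metrics on $S^4$, $\CP$ and $S^2 \times S^2$ have $\beta = 0$, $4$ and $8$ respectively.

The conformal sphere theorem of Chang--Gursky--Yang \cite{CGY3} says that $M$ is diffeomorphic to $S^4$ if $\beta < 4$. Its proof converts the integral condition into a pointwise one by solving a $\sigma_2$-equation, and then applies Margerin's theorem on the Ricci flow \cite{Margerin}. A generalization based on positive isotropic curvature was given by Chen--Zhu \cite{CZ}. Chang--Gursky--Zhang \cite{CGZ} showed that if $b_2 > 0$ and $\beta < 4(1+\eps)$, for a small non-explicit $\eps$, then $M$ is diffeomorphic to $\CP$. They conjectured that $S^4$ and $\CP$ are the only possibilities in the whole range $\beta < 8$. Further gap theorems for $\beta$, again with small constants, were recently obtained by Lai \cite{Lai}.

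The number $8$ comes from an inequality of Gursky:
\begin{align} \label{Gineq}
\int |W^+|^2\, dV \geq \frac{4\pi^2}{3} (2\chi + 3\tau), \qquad \text{or equivalently} \qquad \int |W^+|^2\, dV \geq 4\sigma.
\end{align}
He proved it for metrics with $Y > 0$ when $b^+ > 0$ in \cite{Gu1}, and when $\delta W^+ = 0$ and $W^+ \not\equiv 0$ in \cite{Gu2}. Together with Freedman's classification, the first of these results determines the homeomorphism type of $M$ when $\beta < 8$. The content of the conjecture is thus that the smooth structure is standard.

\subsection{Statement of results}

We start from the critical points of the Weyl energy, the Bach-flat metrics, and show that (\ref{Gineq}) holds for all of them which are not anti-self-dual.

\begin{thm} \label{Bachthm}
Let $(M^4,g)$ be a closed oriented Bach-flat manifold with $Y(g) > 0$ and $W^+ \not\equiv 0$. Then (\ref{Gineq}) holds, with equality if and only if $g$ is conformal to an Einstein metric with $\N W^+ = 0$.
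\end{thm}

The metrics in the equality case are K\"ahler--Einstein, after passing to a double cover if necessary. Combining Theorem \ref{Bachthm} with a minimization of the Weyl energy, we obtain the conjecture, together with its borderline case.

\begin{thm} \label{CGZthm}
Let $(M^4,g)$ be a closed oriented manifold with $Y(g) > 0$ and $\sigma(g) > 0$.
\begin{enumerate}
\item If $\beta(g) < 8$, then $M$ is diffeomorphic to $S^4$ or $\CP$.
\item If $\beta(g) = 8$, then either $M$ is diffeomorphic to $S^4$ or $\CP$, or $(M,g)$ is conformal to an isometric quotient of the product of two unit two-spheres.
\end{enumerate}
\end{thm}

In fact no assumption on $W^-$ is needed in order to identify the manifold. Our main result lists all smooth four-manifolds on which (\ref{Gineq}) can fail. We write $k\CPb$ for the oriented connected sum of $k$ copies of $\CPb$, with $0\CPb = S^4$.

\begin{thm} \label{mainthm}
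Let $(M^4,g)$ be a closed oriented manifold with $Y(g) > 0$. If $M$ is not diffeomorphic, as an oriented manifold, to one of
\begin{align*}
S^4, \qquad \CPb, \qquad 2\CPb, \qquad 3\CPb,
\end{align*}
then
\begin{align*}
\int |W^+|^2\, dV \geq \frac{4\pi^2}{3} (2\chi + 3\tau).
\end{align*}
In this case equality holds if and only if either $W^+ \equiv 0$ and $2\chi + 3\tau = 0$, or $g$ is conformal to an Einstein metric with $\N W^+ = 0$ and $W^+ \neq 0$.
\end{thm}

\begin{rmk}
None of the four exceptions can be removed. Each carries anti-self-dual metrics of positive scalar curvature \cite{Poon1,LeBrun}, and $2\chi + 3\tau = 4 - k$ on $k\CPb$. The constant is attained by every K\"ahler--Einstein del Pezzo surface.
\end{rmk}

\begin{rmk}
By (\ref{CGB}), the hypotheses $\sigma > 0$ and $\beta < 8$ amount to $\int |W|^2 < \frac{16}{3}\pi^2\chi$. In particular, a metric of positive scalar curvature on an exotic four-sphere would have $\int |W|^2 > \frac{32}{3}\pi^2$. The threshold given by \cite{CGY3} is $8\pi^2$.
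\end{rmk}

The proof has an analytic part and a variational part. For Theorem \ref{Bachthm} we use Weitzenb\"ock formulas both for $W^+$ and for its divergence, an idea which appears in the work of Gover--Gursky \cite{GG} on the anti-self-dual deformation complex. These formulas scale differently from one another and from (\ref{Gineq}), so they can only be combined in a well-chosen conformal metric. The main new point is to choose that metric by solving an obstacle problem. We arrange that Gursky's modified scalar curvature $R - 2\sqrt6\,|W^+|$ is nonnegative, and vanishes except where $|W^+|$ takes its maximum value. On its support all powers of $|W^+|$ are then constant, and the mismatch disappears.

For the variational part we follow Bour \cite{Bour}, who used fourth order gradient flows to prove a version of the sphere theorem under a stronger pinching assumption. We start such a flow very close to the infimum of its energy. This forces the conformal compactification of any singularity model to violate (\ref{Gineq}) if $M$ does, so that the model is anti-self-dual. When $\beta < 8$ there is no such model. In general we remove it by surgery, argue by induction in the category of orbifolds, and glue the pieces back together. The outcome is an anti-self-dual metric of positive scalar curvature on $M$, and twistor theory then identifies the smooth structure.

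\subsection{Outline}
Section \ref{bckgrnd} fixes notation and states the known results on Bach-flat and anti-self-dual metrics that we use. In \S \ref{rigiditysec} we prove Theorem \ref{Bachthm}, along with a version for orbifolds. In \S \ref{flowsec} we minimize the Weyl energy and analyze the bubbles. Theorems \ref{CGZthm} and \ref{mainthm} are proved in \S \ref{classsec}.

\section{Background} \label{bckgrnd}

In this section we collect formulas and quote several theorems. An \emph{orbifold} will always be connected, oriented and four-dimensional, with finitely many singular points. Each is modelled on $\mathbb R^4/\Gamma$ for a finite group $\Gamma \subset SO(4)$ acting freely on $S^3$. Tensors are smooth in uniformizing charts, and $\chi$ denotes the orbifold Euler characteristic. We omit the volume form from integrals.

\subsection{Curvature and conformal invariants}

Two-forms are normed so that $|e^1 \wedge e^2| = 1$, and the curvature operator $\RR$ of the unit sphere is the identity. Let $E$ be the trace-free Ricci tensor and put $s = R/12$. On $\Lambda^+$ we have $\RR = W^+ + sI + B$, where $B : \Lambda^+ \to \Lambda^-$ is given by
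\begin{align} \label{Bdef}
(B\omega)(X,Y) = \tfrac12 \big( \omega(EX,Y) + \omega(X,EY) \big), \qquad |B|^2 = \tfrac14 |E|^2.
\end{align}
Thus
\begin{align} \label{sigma2}
4\sigma_2(A) = \tfrac1{24} R^2 - \tfrac12 |E|^2 = 6s^2 - 2|B|^2.
\end{align}
On a compact orbifold we set
\begin{align*}
\WW(g) = \int |W^+|^2, \qquad \PP(g) = 4\sigma(g) - \WW(g),
\end{align*}
so that (\ref{Gineq}) fails exactly when $\PP(g) > 0$. By Chern--Weil theory the numbers
\begin{align} \label{charnumbers}
4\sigma + 2\WW = \PP + 3\WW, \qquad \int \big( |W^+|^2 - |W^-|^2 \big)
\end{align}
do not depend on the metric. On a manifold the first equals $4\pi^2(2\chi + 3\tau)$. We write $Q(u) = \int (6|\N u|^2 + Ru^2)$, and call $g$ \emph{positive} if $Y(g) > 0$.

\begin{lemma} \label{Ylemma}
Let $g$ be a positive metric on a compact orbifold, and let $\Gamma$ be the local group at any point. Then
\begin{align*}
\inf_{[g]} \int R^2 = Y(g)^2, \qquad 4\sigma(g) \leq \frac{Y(g)^2}{24} \leq \frac{16\pi^2}{|\Gamma|}.
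\end{align*}
\end{lemma}

\begin{proof}
Testing with constants gives $Y \leq \|R\|_{L^2}$ for each metric in the class. Conversely, let $g$ have unit volume. For $2 < p < 4$ let $u > 0$ minimize $Q$ subject to $\int u^p = 1$, with minimum $Y_p > 0$. The metric $u^2 g$ has scalar curvature $Y_p u^{p-4}$, whose squared $L^2$-norm is $Y_p^2 \int u^{2p-4} \leq Y_p^2$. Since $\limsup_{p \to 4} Y_p \leq Y$, the first claim follows. The bound for $\sigma$ then follows from (\ref{sigma2}). The last inequality is Aubin's bound, obtained by concentrating a radial test function in a uniformizing chart.
\end{proof}

\begin{lemma} \label{patch}
Let a compact orbifold be covered by two open sets, and suppose $Q(u) \geq c\|u\|_{L^4}^2$, with $c > 0$, for all $u$ supported in either one. Let $\phi_1, \phi_2$ be subordinate to this cover, with $\phi_1^2 + \phi_2^2 = 1$. Then
\begin{align*}
Y \geq c - 6 \big( \|\N \phi_1\|_{L^4}^2 + \|\N \phi_2\|_{L^4}^2 \big).
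\end{align*}
\end{lemma}

\begin{proof}
We have $Q(u) = \sum_j Q(\phi_j u) - 6 \sum_j \int |\N \phi_j|^2 u^2$ and $\|u\|_{L^4}^2 \leq \sum_j \|\phi_j u\|_{L^4}^2$. Now apply H\"older's inequality.
\end{proof}

The error term is conformally invariant. It can be made arbitrarily small if the two sets overlap in a sufficiently long cylinder.

\subsection{Bach-flat and anti-self-dual metrics}

Let $U$ be a section of $S^2_0 \Lambda^+$, the bundle of trace-free symmetric endomorphisms of $\Lambda^+$. We view $U$ as a self-dual two-form with values in $\Lambda^+$. Let $d$ be the covariant exterior derivative on $\Lambda^+$-valued forms and $d^*$ its adjoint. On one-forms write $d = d^+ + d^-$. Define
\begin{align*}
\BB U = d^- d^* U - BU \in \Lambda^- \otimes \Lambda^+,
\end{align*}
where $BU$ denotes the composition. Contraction identifies $\Lambda^- \otimes \Lambda^+$ with the trace-free symmetric two-tensors. By (\ref{Bdef}), it takes $-\BB U$ to the symmetric part of
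\begin{align*}
\N^k \N^l U_{ikjl} + \tfrac12 E^{kl} U_{ikjl}.
\end{align*}
This is the standard conformally covariant operator: the equation $\BB U = 0$ is preserved when $g$ is replaced by $u^2 g$ and the endomorphism $U$ by $u^{-2}U$. The Bach tensor is a constant multiple of $\BB W^+$, so $g$ is Bach-flat exactly when $\BB W^+ = 0$. If $W^+ \equiv 0$, then $\ker \BB$ is the obstruction space of the anti-self-dual deformation complex, and $g$ is called \emph{unobstructed} if this kernel is trivial.

The next statement combines results of Tian--Viaclovsky \cite{TV1,TV2,TV3} with the decay and removable singularity theorems of Streets \cite{Streets} and Ache--Viaclovsky \cite{AV1}.

\begin{thm} \label{ALEthm}
Let $(X,g)$ be a complete noncompact orbifold which is Bach-flat and scalar-flat, with $\int |\Rm|^2 < \infty$. Suppose $Q(u) \geq c\|u\|_{L^4}^2$, with $c > 0$, for all compactly supported $u$.
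\begin{enumerate}
\item Either $g$ is flat, or $\int |\Rm|^2 \geq \eps_0(c) > 0$.
\item $X$ has finitely many ends. Each is asymptotic to a cone $\mathbb R^4/\Gamma$, in coordinates in which $\partial^m (g - \delta) = O(r^{-2-m})$ for all $m \geq 0$.
\item Adding one point to each end gives a compact orbifold $\hX$, to which $[g]$ extends as a smooth Bach-flat conformal class.
\end{enumerate}
\end{thm}

To deduce (3) from the cited results, invert the coordinates in (2). Then $r^{-4}g$ extends to a $C^{1,1}$ orbifold metric. A local conformal change, by a factor of class $W^{2,p}$ for all $p$, makes it scalar-flat, and the removable singularity theorem applies.

We will also need the gluing theorem of Donaldson--Friedman \cite{DF} and Floer \cite{Floer}, in the orbifold form due to Kovalev--Singer \cite{KoS} and Ache--Viaclovsky \cite{AV2}. Let $M_1, M_2$ be compact Riemannian orbifolds, and identify the links of two points $p_j \in M_j$ by an orientation-reversing isometry. After a conformal change each $M_j \setminus \{p_j\}$ has an asymptotically cylindrical end. Splicing these ends along a neck of length $T$ gives a metric $g_T$ on the connected sum $M_1 \# M_2$.

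\begin{thm} \label{gluethm}
If $M_1$ and $M_2$ are anti-self-dual and unobstructed, then for large $T$ there are anti-self-dual metrics $g_T + h_T$ on $M_1 \# M_2$ with $\|h_T\|_{C^2(g_T)} \to 0$ as $T \to \infty$.
\end{thm}

\begin{rmk} \label{gluepositive}
If $M_1$ and $M_2$ are positive, then so is $g_T + h_T$ for large $T$. Indeed, Lemma \ref{patch} bounds $Y(g_T)$ below by a positive constant. The scalar curvature of $g_T$ is bounded, and is at least $1$ outside a set of bounded volume. Hence $\int (|\N u|^2 + u^2) \leq C Q(u)$ for $g_T$, with $C$ independent of $T$. Such an inequality persists under perturbations which are small in $C^2$.
\end{rmk}

Finally we recall the classification due to Kuiper \cite{Kuiper}, Poon \cite{Poon1,Poon2} and Pedersen--Poon \cite{PP}.

\begin{thm} \label{Poonthm}
Let $(M^4,g)$ be a closed, simply connected, positive anti-self-dual manifold with $k = b_2(M) \leq 3$. Then $M$ is diffeomorphic to $k\CPb$. If $k = 0$ then $g$ is conformal to the round metric, and if $k = 1$ it is conformal to the Fubini--Study metric.
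\end{thm}

\section{Rigidity of Bach-flat metrics} \label{rigiditysec}

In this section we prove Theorem \ref{Bachthm}. The same argument gives the vanishing theorem needed for gluing, and we treat the two together. Throughout, $(M,g)$ is a compact orbifold and $U \not\equiv 0$ is a section of $S_0^2\Lambda^+$ such that
\begin{align} \label{Uhyp}
\BB U = 0, \qquad W^+ = tU, \qquad t \in \{0,1\}.
\end{align}
If $t = 1$ the metric is Bach-flat, and if $t = 0$ it is anti-self-dual and obstructed. Set
\begin{align*}
v = \sqrt{\tfrac23}\, |U|, \qquad w = tv, \qquad y = 2s - w = \tfrac16 \big( R - 2\sqrt6\, |W^+| \big).
\end{align*}
Since $U$ is trace-free, its eigenvalues lie in $[-v,v]$ and $18 \det U \leq \sqrt6\, |U|^3 = 3v|U|^2$. By (\ref{sigma2}),
\begin{align} \label{Pformula}
\PP(g) = \int \big( 6s^2 - \tfrac32 w^2 - 2|B|^2 \big) = \int \big( \tfrac32 y^2 + 3wy - 2|B|^2 \big).
\end{align}

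\subsection{Weitzenb\"ock formulas}

Let $\omega_1, \omega_2, \omega_3$ be a local orthonormal frame of $\Lambda^+$. Define almost complex structures by $g(J_a X, Y) = \sqrt2\, \omega_a(X,Y)$, and order the frame so that $J_1 J_2 = J_3$. We identify vectors with one-forms, and write
\begin{align*}
\zeta = d^* U = \sum_b \zeta_b \otimes \omega_b.
\end{align*}
At a point where $\N \omega_a = 0$ we have $\zeta_b = -\frac1{\sqrt2} \sum_a J_a \N U_{ab}$. The Cauchy--Schwarz inequality and the fact that $U$ is symmetric and trace-free give
\begin{align} \label{zetaprops}
|\zeta|^2 \leq \tfrac32 |\N U|^2, \qquad J_1 \zeta_1 + J_2 \zeta_2 + J_3 \zeta_3 = 0.
\end{align}
Put $\rho_c = \sqrt2\, \RR \omega_c$. The curvature of $\Lambda^+$ is then
\begin{align} \label{Fformula}
F \omega_b = - \sum_{a,c} \varepsilon_{cba}\, \rho_c \otimes \omega_a.
\end{align}
It follows that $\sum_{i,j} \IP{F(e_i,e_j)\zeta(e_i), \zeta(e_j)} = q^+ + q^-$, where
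\begin{align*}
q^{\pm} = -2 \big( \rho_1^{\pm}(\zeta_2,\zeta_3) + \rho_2^{\pm}(\zeta_3,\zeta_1) + \rho_3^{\pm}(\zeta_1,\zeta_2) \big)
\end{align*}
and $\rho_c^{\pm}$ is the component of $\rho_c$ in $\Lambda^{\pm}$.

\begin{lemma} \label{qlemma}
One has
\begin{align*}
q^- = \sum_a E(\zeta_a,\zeta_a), \qquad q^+ \geq (s - w)|\zeta|^2.
\end{align*}
\end{lemma}

\begin{proof}
By (\ref{Bdef}), $-2\rho_1^-(\zeta_2,\zeta_3) = E(\zeta_2, J_1\zeta_3) - E(\zeta_3, J_1\zeta_2)$. Summing over cyclic permutations and regrouping,
\begin{align*}
q^- = \sum_{\mathrm{cyclic}} E(\zeta_1, J_3\zeta_2 - J_2\zeta_3).
\end{align*}
Applying $J_1$ to the identity in (\ref{zetaprops}) gives $J_3\zeta_2 - J_2\zeta_3 = \zeta_1$. This proves the first claim.

For the second, choose the frame so that $W^+\omega_a = \lambda_a \omega_a$ at the given point. Let $\eta_a = J_a \zeta_a$, so that $\eta_1 + \eta_2 + \eta_3 = 0$. Then
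\begin{align*}
\IP{J_1\zeta_2, \zeta_3} = \IP{\eta_2,\eta_3} = |\eta_1|^2 - \tfrac12 |\zeta|^2,
\end{align*}
and likewise for the cyclic permutations. Since $\sum \lambda_a = 0$,
\begin{align*}
q^+ = -2\sum_a (s + \lambda_a)\big( |\eta_a|^2 - \tfrac12|\zeta|^2 \big) = s|\zeta|^2 - 2\sum_a \lambda_a |\eta_a|^2.
\end{align*}
If $x \in \mathbb R^3$ and $\sum x_a = 0$, then $\sum x_a^4 = \frac12|x|^4$, and so
\begin{align*}
\sum_a \lambda_a x_a^2 = \sum_a \lambda_a \big( x_a^2 - \tfrac13|x|^2 \big) \leq \frac{|W^+|}{\sqrt6}\, |x|^2 = \frac{w}{2}\, |x|^2.
\end{align*}
Applying this to each of the four coordinates of the vectors $\eta_a$ finishes the proof.
\end{proof}

\begin{lemma} \label{Bochner}
Under the hypothesis (\ref{Uhyp}) one has
\begin{align}
\tfrac12 \Delta |U|^2 &\geq |\N U|^2 + 3y|U|^2 - 2\IP{d^+\zeta, U}, \label{B1} \\
\int \big( |d^+\zeta|^2 + 2y|\zeta|^2 \big) &\leq \frac53 \int v^2 |B|^2. \label{B2}
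\end{align}
If $t = 1$, then in addition
\begin{align} \label{B3}
\int y |U|^2 \leq \frac49 \int v|B|^2.
\end{align}
\end{lemma}

\begin{proof}
Since $U$ is self-dual, $(dd^* + d^*d)U = 2d^+\zeta$. For $W^+ = tU$, the Weitzenb\"ock formula on $S^2_0\Lambda^+$ (cf. \cite[16.73]{Besse}) reads
\begin{align*}
2\IP{d^+\zeta, U} = \IP{\N^*\N U, U} + 6s|U|^2 - 18\, t \det U.
\end{align*}
As $18\, t\det U \leq 3w|U|^2$, this gives (\ref{B1}).

Next we prove (\ref{B2}). By (\ref{Fformula}), $d^*\zeta = d^*d^*U$ is a multiple of the skew part of $(W^+ + sI)U$, so it vanishes. We have $\Ric = 3sg + E$. By Lemma \ref{qlemma}, the Bochner formula for bundle-valued one-forms therefore becomes
\begin{align} \label{sumid}
\int \big( |d^+\zeta|^2 + |d^-\zeta|^2 \big) = \int \big( |\N\zeta|^2 + 3s|\zeta|^2 + q^+ + 2q^- \big).
\end{align}
On the other hand, Stokes' theorem and (\ref{Fformula}) give
\begin{align} \label{diffid}
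\int \big( |d^+\zeta|^2 - |d^-\zeta|^2 \big) = \int \IP{d\zeta \wedge d\zeta} = \int \IP{\zeta \wedge d^2\zeta} = 2\int \sum_{\mathrm{cyclic}} \rho_1 \wedge \zeta_2 \wedge \zeta_3 = \int \big( q^- - q^+ \big).
\end{align}
Subtracting twice (\ref{diffid}) from (\ref{sumid}) removes the trace-free Ricci tensor. Using $|\N\zeta|^2 \geq \frac12|d\zeta|^2$ and Lemma \ref{qlemma}, we find
\begin{align*}
\int \big( 3|d^-\zeta|^2 - |d^+\zeta|^2 \big) &= \int \big( |\N\zeta|^2 + 3s|\zeta|^2 + 3q^+ \big) \\
&\geq \int \big( \tfrac12|d^+\zeta|^2 + \tfrac12|d^-\zeta|^2 + 3y|\zeta|^2 \big).
\end{align*}
The equation $\BB U = 0$ gives $|d^-\zeta| = |BU| \leq v|B|$, and (\ref{B2}) follows.

Finally let $U = W^+$. By the second Bianchi identity the $\Lambda^+$-valued two-form $W^+ + sI + B$ is closed. Its first two terms are self-dual and the third is anti-self-dual, so
\begin{align*}
\zeta + d^*(sI) = d^*B.
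\end{align*}
The components of $d^*(sI)$ are $-\frac1{\sqrt2}J_b \N s$, so it is pointwise orthogonal to $\zeta$ by (\ref{zetaprops}). Hence
\begin{align*}
\int |\zeta|^2 = \int \IP{d^-\zeta, B} = \int \IP{BU, B} \leq \int v|B|^2.
\end{align*}
Integrating (\ref{B1}) and using the inequality in (\ref{zetaprops}),
\begin{align*}
3\int y|U|^2 \leq \int \big( 2|\zeta|^2 - |\N U|^2 \big) \leq \frac43 \int |\zeta|^2.
\end{align*}
These two estimates give (\ref{B3}).
\end{proof}

\begin{rmk} \label{roughrmk}
The hypothesis (\ref{Uhyp}) is conformally invariant, so (\ref{Pformula}) and Lemma \ref{Bochner} hold for $(u^2 g, u^{-2}U)$ for every smooth $u > 0$. Each term involves at most two derivatives of $u$, and grows at most quadratically in the second derivatives. By approximation, they remain true when $u > 0$ is only of class $W^{2,p}$ for some $p > 4$. In that case (\ref{B1}) holds almost everywhere.
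\end{rmk}

\subsection{An obstacle problem}

Following \cite{Gu1}, consider the operator
\begin{align*}
L = -6\Delta + R - 2\sqrt6\,|W^+|.
\end{align*}
Under the change $\tilde g = u^2 g$, $\tilde U = u^{-2}U$ we have
\begin{align} \label{conflaw}
6\tilde y = u^{-3}Lu, \qquad \tilde v = u^{-2}v.
\end{align}

\begin{lemma} \label{obstacle}
Suppose $L$ is positive definite. Then there is a function $u > 0$, of class $W^{2,p}$ for all $p < \infty$, such that
\begin{align} \label{gauge}
\tilde v \leq 1, \qquad \tilde y \geq 0, \qquad \tilde y\,(1 - \tilde v) = 0
\end{align}
almost everywhere. Moreover $\tilde y \not\equiv 0$.
\end{lemma}

\begin{proof}
After a conformal change by a smooth $C^2$-approximation of the first eigenfunction of $L$, we may assume that the potential of $L$ is positive. Let $u$ minimize the quadratic form of $L$ on the closed convex set $\{u \in W^{1,2} : u \geq \sqrt v\}$. Then $u$ is a nonnegative weak supersolution of $L$, and $u \not\equiv 0$ because $v \not\equiv 0$. By the weak Harnack inequality, $u \geq c$ for some $c > 0$.

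The obstacle $\sqrt v$ is smooth where it is positive. Choose a smooth function $\psi$ with $0 \leq \psi \leq \sqrt v$ and $\psi = \sqrt v$ on $\{\sqrt v \geq c/2\}$. If $\varphi \geq \psi$, then $\frac12(u + \varphi) \geq \sqrt v$. It follows that $u$ also solves the variational inequality with the smooth obstacle $\psi$. By the regularity theory for this problem \cite[Chapter IV]{KS}, $u \in W^{2,p}$ for all $p < \infty$, $Lu \geq 0$, and $Lu = 0$ on $\{u > \sqrt v\}$. In view of (\ref{conflaw}) this is (\ref{gauge}). Lastly, $Lu \not\equiv 0$ since $L$ is injective.
\end{proof}

\subsection{The rigidity theorem}

\begin{prop} \label{keyprop}
If (\ref{Uhyp}) holds and $L$ is positive definite, then $\PP(g) < 0$.
\end{prop}

\begin{proof}
We compute in the metric of Lemma \ref{obstacle}, as allowed by Remark \ref{roughrmk}, and drop the tildes. Let $K = \int |B|^2$. Almost everywhere on the set $\{v = 1\}$ we have $|U|^2 = \frac32$ and $\Delta|U|^2 = 0$. There (\ref{B1}) gives $0 \leq 3y|U| \leq 2|d^+\zeta|$, and so $\frac32 y^2 \leq \frac49|d^+\zeta|^2$. Off this set $y = 0$. Since $y \geq 0$ and $v \leq 1$, (\ref{B2}) now yields
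\begin{align} \label{key1}
\int \tfrac32 y^2 \leq \frac49 \cdot \frac53\, K = \frac{20}{27}K.
\end{align}
In particular $K > 0$.

If $t = 0$ then $wy = 0$. If $t = 1$ then $3wy = 2y|U|^2$ by (\ref{gauge}), and we may use (\ref{B3}). In both cases
\begin{align} \label{key2}
\int 3wy \leq \frac89 K.
\end{align}
Substituting (\ref{key1}) and (\ref{key2}) into (\ref{Pformula}) we obtain
\begin{align*}
\PP(g) \leq \Big( \frac{20}{27} + \frac89 - 2 \Big)K = -\frac{10}{27}K < 0. & \qedhere
\end{align*}
\end{proof}

\begin{cor} \label{rigiditycor}
Let $g$ be a positive Bach-flat metric on a compact orbifold, with $\PP(g) > 0$. Then $g$ is anti-self-dual and unobstructed.
\end{cor}

\begin{proof}
By H\"older's inequality,
\begin{align} \label{Lpos}
\int uLu \geq \big( Y - \sqrt{24\WW} \big) \|u\|_{L^4}^2.
\end{align}
Lemma \ref{Ylemma} gives $Y^2 \geq 96\sigma > 24\WW$, so $L$ is positive definite. Proposition \ref{keyprop} with $t = 1$ shows that $W^+ \equiv 0$. The case $t = 0$ then shows that $\ker \BB = 0$.
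\end{proof}

For smooth anti-self-dual manifolds, the vanishing of $\ker \BB$ is a special case of the theorem of Gover--Gursky \cite{GG}.

\begin{proof}[Proof of Theorem \ref{Bachthm}]
The inequality is contained in Corollary \ref{rigiditycor}. Suppose $\PP(g) = 0$. Then $L$ is not positive definite, by Proposition \ref{keyprop}, so (\ref{Lpos}) gives $Y^2 \leq 24\WW = 96\sigma$. A Yamabe metric in $[g]$ has $96\sigma = Y^2 - 12\int|E|^2$. It is therefore Einstein, with $\int |W^+|^2 = \frac1{24}\int R^2$. For an Einstein metric with $R > 0$ and $W^+ \not\equiv 0$, this last identity is equivalent to $\N W^+ = 0$ by \cite{Gu2,GL}. This proves both directions of the equality statement.
\end{proof}

\section{Minimizing via a fourth order flow} \label{flowsec}

In this section we try to minimize $\WW$ among positive metrics on a compact orbifold $M$, and we describe what happens when this fails. Define
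\begin{align*}
\PP(M) = \sup \{ \PP(g) : Y(g) > 0 \} \leq 16\pi^2.
\end{align*}
By (\ref{charnumbers}), maximizing $\PP$ is the same as minimizing $\WW$.

\subsection{The flow}

For $\lambda > 0$ let
\begin{align*}
F_\lambda(g) = \WW(g) + \lambda \int R^2.
\end{align*}
Its gradient is a constant multiple of the Bach tensor plus $2\lambda(\N^2 R - (\Delta R)g - RE)$. Taking the trace shows that critical metrics satisfy $\Delta R = 0$. The negative gradient flow of $F_\lambda$ preserves the volume. By (\ref{charnumbers}) it keeps $\int|\Rm|^2$ bounded. Up to a rescaling of time it is one of the flows studied by Bour \cite{Bour}, who proved the following two facts.
\begin{enumerate}
\item[(F1)] There is a smooth solution for a short time with any given initial metric.
\item[(F2)] If $|\Rm| \leq K$ and $\int|\Rm|^2 \leq \Lambda$ on a time interval of length $K^{-2}$, then at its final time $\int|\N^m\Rm|^2 \leq C(m,\lambda)\Lambda K^m$ for all $m$.
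\end{enumerate}

\begin{rmk}
These facts are stated in \cite{Bour} for closed manifolds, and that case suffices for Theorem \ref{CGZthm}. For Theorem \ref{mainthm} we use them on compact orbifolds, where the proofs are the same. Indeed, (F1) follows from DeTurck's trick and linear parabolic theory, both of which are equivariant in uniformizing charts. The proof of (F2) uses only the evolution equations of the curvature, integration by parts, and interpolation inequalities whose constants do not depend on the underlying space. For the Cheeger--Gromov compactness theorem on orbifolds see \cite{KL}.
\end{rmk}

\begin{lemma} \label{flowlemma}
Let $g(t)$, $0 \leq t < T$, be a maximal solution of the flow with $\inf_t Y(g(t)) > 0$. Then one of the following holds.
\begin{enumerate}
\item A sequence $g(t_i)$ converges smoothly, modulo diffeomorphisms, to a critical metric of $F_\lambda$ on $M$.
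\item A sequence of rescalings of metrics $g(t_i)$ converges, in the smooth pointed sense, to a complete, noncompact, non-flat orbifold which is Bach-flat and scalar-flat.
\end{enumerate}
\end{lemma}

\begin{proof}
When $|\Rm| \leq K$, the lower bound for $Y$ gives a uniform Sobolev inequality at the scale $K^{-1/2}$, and hence a lower bound for the volume of balls of that radius. Thus (F2) gives pointwise bounds for all derivatives of the curvature, and the compactness theorem applies.

If the curvature is bounded on $[0,T)$, then $T = \infty$ by (F1), and the diameter is bounded because the volume is. Choosing times at which the $L^2$-norm of the gradient tends to zero gives (1).

Otherwise choose $t_i \to T$ and points $x_i$ such that $K_i = |\Rm|(x_i,t_i)$ is the maximum of $|\Rm|$ on $M \times [0,t_i]$, and $K_i \to \infty$. A subsequence of the flows $K_i\, g(t_i + K_i^{-2}t)$, $-1 \leq t \leq 0$, based at $x_i$, converges smoothly. The limit is complete, is not flat, and has infinite volume. It is stationary, because $F_\lambda$ is scale invariant, nonnegative and nonincreasing. Its scalar curvature is therefore harmonic and in $L^2$, so it vanishes. The critical equation then says that the limit is Bach-flat.
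\end{proof}

\begin{defn}
A positive metric $g$ on $M$ is \emph{$\eps$-optimal} if
\begin{align*}
\PP(g) \geq \PP(M) - \eps, \qquad \int R^2 \leq Y(g)^2 + 24\eps.
\end{align*}
Both conditions are scale invariant. An \emph{$\eps$-bubble} of $M$ is a complete, noncompact, non-flat, Bach-flat and scalar-flat orbifold which is a smooth pointed limit of $\eps$-optimal metrics on $M$.
\end{defn}

\begin{prop} \label{alternative}
Suppose $\PP(M) > 2\eps > 0$. Then $M$ admits a positive anti-self-dual metric, or $M$ has an $\eps$-bubble.
\end{prop}

\begin{proof}
Let $m_\lambda$ be the infimum of $F_\lambda$ over positive metrics, and $m_0$ that of $\WW$. Let $\mathcal S_\lambda$ be the set of positive metrics of unit volume with $F_\lambda \leq m_\lambda + 24\lambda\eps$. By Lemma \ref{Ylemma}, every positive metric satisfies
\begin{align*}
m_\lambda \leq \WW(g) + \lambda Y(g)^2 \leq \WW(g) + 384\pi^2\lambda.
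\end{align*}
So for $g \in \mathcal S_\lambda$ we have $\int R^2 \leq Y(g)^2 + 24\eps$ and $\WW(g) \leq m_0 + \lambda(384\pi^2 + 24\eps)$. Hence for small $\lambda$ all metrics in $\mathcal S_\lambda$ are $\eps$-optimal. In particular they satisfy $Y^2 \geq 24\PP \geq 24\eps$. Since $Y$ depends continuously on the metric, $\mathcal S_\lambda$ is preserved by the flow and is closed under smooth limits.

Now apply Lemma \ref{flowlemma} to a flow starting in $\mathcal S_\lambda$. Either we obtain an $\eps$-bubble, or for every small $\lambda$ we obtain a critical metric $g_\lambda \in \mathcal S_\lambda$. In the latter case the scalar curvature of $g_\lambda$ is constant and bounded independently of $\lambda$, and its Bach tensor is a fixed multiple of $\lambda RE$. Thus $\Delta \Ric = \Rm * \Ric$, with coefficients that stay bounded as $\lambda \to 0$. For this elliptic system a curvature bound implies bounds on all derivatives (see \cite{TV1}).

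Let $\lambda \to 0$. If the curvature of $g_\lambda$ is unbounded, rescaling at its maximum produces an $\eps$-bubble. If it is bounded, a subsequence converges to an $\eps$-optimal Bach-flat metric on $M$. This metric is anti-self-dual by Corollary \ref{rigiditycor}.
\end{proof}

\subsection{Structure of the bubbles}

Let $X$ be an $\eps$-bubble, arising as the limit of $\eps$-optimal metrics $g_i$. After passing to a subsequence, $Y(g_i)$, $\sigma(g_i)$ and $\WW(g_i)$ have limits $Y_\infty$, $\sigma_\infty$ and $\WW_\infty$. They satisfy
\begin{align} \label{limits}
\tfrac1{24} Y_\infty^2 \geq 4\sigma_\infty \geq 4\sigma_\infty - \WW_\infty \geq \PP(M) - \eps.
\end{align}

\begin{prop} \label{bubbleprop}
Suppose $\PP(M) > 2\eps$. Then $X$ has exactly one end, asymptotic to some $\mathbb R^4/\Gamma$. Its compactification $\hX$ is positive, anti-self-dual and unobstructed, and
\begin{align}
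\frac12\int_X |E|^2 &\leq \frac{Y(\hX)^2}{24} - 4\sigma_\infty + \eps, \label{bub1} \\
4\sigma(\hX) = \frac{16\pi^2}{|\Gamma|} - \frac12\int_X |E|^2 &\geq 4\sigma_\infty - \eps > \WW_\infty. \label{bub2}
\end{align}
\end{prop}

\begin{proof}
The bound on $\int|\Rm|^2$ passes to the limit, and $Q(u) \geq Y_\infty\|u\|^2_{L^4}$ for compactly supported functions on $X$. So Theorem \ref{ALEthm} applies. Points have zero capacity, and therefore $Y(\hX) \geq Y_\infty > 0$. By (\ref{sigma2}) and $\eps$-optimality,
\begin{align*}
\frac12\int_M |E_{g_i}|^2 = \frac1{24}\int_M R_{g_i}^2 - 4\sigma(g_i) \leq \frac{Y(g_i)^2}{24} - 4\sigma(g_i) + \eps,
\end{align*}
which gives (\ref{bub1}).

Let $\Gamma_1, \dots, \Gamma_m$ be the groups of the ends. The Chern--Gauss--Bonnet formula on $X$ reads
\begin{align} \label{CGBX}
8\pi^2\chi(X) = \int_X \big( |W|^2 - \tfrac12|E|^2 \big) + \sum_{j=1}^m \frac{8\pi^2}{|\Gamma_j|}.
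\end{align}
Compare this with the formula on $\hX$, where $\chi(\hX) = \chi(X) + \sum 1/|\Gamma_j|$. The Weyl terms cancel, and we obtain
\begin{align*}
4\sigma(\hX) = \sum_{j=1}^m \frac{16\pi^2}{|\Gamma_j|} - \frac12\int_X|E|^2 \geq \sum_{j=2}^m \frac{16\pi^2}{|\Gamma_j|} + 4\sigma_\infty - \eps.
\end{align*}
Here we used (\ref{bub1}) and the bound $\frac1{24}Y(\hX)^2 \leq 16\pi^2/|\Gamma_1|$ of Lemma \ref{Ylemma}. By (\ref{limits}), $4\sigma_\infty - \eps > \WW_\infty \geq 0$. If $m \geq 2$ it would follow that $4\sigma(\hX) > 16\pi^2/|\Gamma_2|$, contrary to Lemma \ref{Ylemma}. So $m = 1$, and (\ref{bub2}) holds.

Finally $\WW(\hX) \leq \WW_\infty < 4\sigma(\hX)$, so Corollary \ref{rigiditycor} applies to $\hX$.
\end{proof}

\section{Classification of the underlying manifolds} \label{classsec}

In this section we prove Theorems \ref{CGZthm} and \ref{mainthm}. In both cases the aim is to produce a positive anti-self-dual metric and then apply Theorem \ref{Poonthm}. We first check the topological hypotheses of that theorem.

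\begin{lemma} \label{toplemma}
Let $(M^4,g)$ be a closed oriented manifold with $Y(g) > 0$ and $\PP(g) > 0$. Then $M$ is simply connected, $b^+ = 0$, and $k = b_2(M)$ satisfies
\begin{align} \label{kformula}
4\sigma(g) + 2\WW(g) = 4\pi^2(4 - k), \qquad \int|W^-|^2 = \WW(g) + 12\pi^2 k.
\end{align}
In particular $k \leq 3$.
\end{lemma}

\begin{proof}
Since $\sigma > 0$, the class contains a metric of positive Ricci curvature \cite{CGY1}. So $\pi_1(M)$ is finite, and the universal cover also satisfies the hypotheses. By \cite{Gu1} both manifolds have $b^+ = 0$. Hence both have $\chi + \tau = 2(1 - b_1 + b^+) = 2$, and the covering is trivial. Now (\ref{kformula}) follows from (\ref{CGB}).
\end{proof}

\subsection{The Chang--Gursky--Zhang conjecture}

\begin{proof}[Proof of Theorem \ref{CGZthm}]
Suppose $\beta(g) < 8$, and orient $M$ so that $\int|W^+|^2 \leq \int|W^-|^2$. Then $\PP(g) > 0$. By (\ref{kformula}) we have $12\pi^2 k < 8\sigma(g) \leq 8\pi^2(4-k)$, so $k \leq 1$. In view of Proposition \ref{alternative} and Theorem \ref{Poonthm}, it is enough to show that $M$ has no $\eps$-bubble for small $\eps$. Suppose $X$ is one. By Proposition \ref{bubbleprop}, it is diffeomorphic to the interior of a compact domain in $M$ with boundary $S^3/\Gamma$.

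First let $k = 0$. Then $\tau(M) = 0$, so $\int_X|W^-|^2 \leq \WW_\infty < 4\sigma(\hX)$ by (\ref{bub2}). Corollary \ref{rigiditycor}, applied with the opposite orientation, shows that $W^-$ vanishes on $X$ as well as $W^+$. The Mayer--Vietoris sequence and duality give $b_1(X) = b_3(X) = 0$, so $\chi(X) \geq 1$. Then (\ref{CGBX}) forces $E \equiv 0$. Thus $X$ is flat, a contradiction.

Now let $k = 1$. By (\ref{kformula}), the condition $\beta(g) < 8$ means that $4\sigma(g) > 8\pi^2$. Since $\WW_\infty \leq \WW(g) + \eps/3$, for small $\eps$ we also have
\begin{align*}
4\sigma_\infty - \eps > 8\pi^2.
\end{align*}
So $\Gamma$ is trivial by (\ref{bub2}), and $\hX$ is a smooth connected summand of $M$. By Theorem \ref{Poonthm} it is the round sphere or $\CPb$ with the Fubini--Study class. In the first case $4\sigma(\hX) = 16\pi^2$, so $E \equiv 0$ by (\ref{bub2}) and $X$ is flat. In the second case $\frac1{24}Y(\hX)^2 = 4\sigma(\hX) = 12\pi^2$. Then (\ref{bub2}) gives $\frac12\int_X|E|^2 = 4\pi^2$, while (\ref{bub1}) gives $\frac12\int_X|E|^2 < 4\pi^2$. Both cases are impossible, which proves (1).

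Suppose next that $\beta(g) = 8$ and that $M$ is neither $S^4$ nor $\CP$. By (1) and (\ref{CGB}), $g$ minimizes $\int|W|^2$ in the open set of positive metrics, so it is Bach-flat. If $W^+$ vanished identically for one of the two orientations, (\ref{kformula}) would give $8 = 12k/(4-k)$, which has no integer solution. So Theorem \ref{Bachthm} applies for both orientations, and equality must hold for both. The Yamabe metric is then Einstein and locally symmetric, with $W^+ \neq 0$ and $W^- \neq 0$. Its universal cover is a product of two round spheres of equal radius.
\end{proof}

\subsection{Surgery}

Without a bound on $W^-$ we do not exclude bubbles, and instead remove them one at a time. Progress is measured by
\begin{align*}
\EE(M) = \int \big( |W^-|^2 - 3|W^+|^2 \big) - 4\sigma,
\end{align*}
which is independent of the metric by (\ref{charnumbers}). If $\PP(M) > 0$, we may compute it with a positive metric satisfying $\WW < 4\sigma \leq 16\pi^2$. This gives
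\begin{align} \label{Elower}
\EE(M) \geq -64\pi^2.
\end{align}

\begin{lemma} \label{surgery}
Given $a > 0$ there is $c(a) > 0$ with the following property. Let $M$ be a compact orbifold with $\PP(M) > a$ which has no positive anti-self-dual metric. Then $M$ is a connected sum $M' \# \hX$ of compact orbifolds, where $\hX$ carries a positive unobstructed anti-self-dual metric, and
\begin{align*}
\PP(M') > a, \qquad \EE(M') \leq \EE(M) - c(a).
\end{align*}
\end{lemma}

\begin{proof}
Choose $\eps > 0$ with $\PP(M) - 2\eps > a$. By Proposition \ref{alternative} there is an $\eps$-bubble $X = \lim (M,g_i)$, and by Proposition \ref{bubbleprop} its compactification $\hX$ has the stated properties. Let $r$ be the radial coordinate on the end of $X$. Fix a large $\ell$, and then take $i$ so large that a domain in $(M,g_i)$ is as close as we wish to the region of $X$ enclosed by $\{r = \ell^2\}$.

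Remove from $M$ the region enclosed by $\{r = \ell\}$, and replace it by the ball of radius $\ell$ in $\mathbb R^4/\Gamma$. This defines $M'$, and $M = M' \# \hX$. Let $g'$ be flat on this ball and equal to $g_i$ outside $\{r = 2\ell\}$, and interpolate with a cutoff function in between. Below, $o(1)$ denotes a quantity which tends to zero as $\ell \to \infty$.

By Theorem \ref{ALEthm}(2), on $\{r \leq \ell^2\} \subset M'$ the metric $g'$ is within $o(1)$ of the flat metric in $C^0$, and $\int|\Rm|^2 = o(1)$ there. So $Q$ controls the $L^4$-norm uniformly for functions supported in this set. It also does so for functions supported outside $\{r = 2\ell\}$, where $g' = g_i$. Lemma \ref{patch} shows that $g'$ is positive for large $\ell$.

Since $R$ and $W^+$ vanish on $X$, formula (\ref{sigma2}) gives
\begin{align*}
\PP(g') &= \PP(g_i) + \frac12\int_X|E|^2 + o(1), \\
\EE(M') &= \EE(M) - \int_X \big( |W^-|^2 + \tfrac12|E|^2 \big) + o(1).
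\end{align*}
The first line shows that $\PP(M') > a$. By (\ref{limits}) we have $Y_\infty^2 > 24a$. As $X$ is not flat, Theorem \ref{ALEthm}(1) bounds the integral in the second line below by a positive constant depending only on $a$.
\end{proof}

\begin{prop} \label{ASDexistence}
Every compact orbifold with $\PP(M) > 0$ admits a positive anti-self-dual metric.
\end{prop}

\begin{proof}
Suppose not. Then for some $a > 0$ there is a counterexample with $\PP(M) > a$. By (\ref{Elower}) we may choose one for which $\EE(M)$ is within $c(a)/2$ of the infimum over all such counterexamples. Write $M = M' \# \hX$ as in Lemma \ref{surgery}. Then $M'$ is not a counterexample, so it has a positive anti-self-dual metric $g'$. Since $\WW(g') = 0$, we have $\PP(g') = \PP(M') > 0$. By Corollary \ref{rigiditycor}, $g'$ is unobstructed.

The $\Gamma$-invariant inner products at the gluing point of $M'$ form a convex set. Hence the identification of links which defines $M$ is isotopic to one that is isometric for the new metric. Theorem \ref{gluethm} and Remark \ref{gluepositive} now give a positive anti-self-dual metric on $M$, a contradiction.
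\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
If the inequality fails, then $\PP(g) > 0$. By Lemma \ref{toplemma}, $M$ is simply connected with $k = b_2(M) \leq 3$. By Proposition \ref{ASDexistence} it admits a positive anti-self-dual metric. So $M$ is diffeomorphic to $k\CPb$ by Theorem \ref{Poonthm}.

Suppose now that $M$ is not one of these four manifolds and that equality holds. By what we have just shown, $g$ minimizes $\WW$ in the open set of positive metrics, so it is Bach-flat. If $W^+ \equiv 0$ then $2\chi + 3\tau = 0$. Otherwise Theorem \ref{Bachthm} shows that $g$ is conformal to an Einstein metric with $\N W^+ = 0$. Conversely, equality is obvious in the first case. In the second it follows from Theorem \ref{Bachthm}, because Einstein metrics are Bach-flat.
\end{proof}

\end{document}
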